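\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.5in,8.4in}, top=1.3in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\cal C}}
\newcommand{\F}{{\cal F}}
\newcommand{\R}{{\cal R}}
\newcommand{\PP}{{\cal P}}
\newcommand{\Q}{\mathbb{Q}_{\ge 0}}
\newcommand{\prune}{\operatorname{prune}}

\begin{document}

\title{A deterministic $2^{O(\sqrt{k})}n$ algorithm for $k$-cycle\\ in minor-closed graph families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every proper minor-closed family of graphs, a simple cycle of size exactly $k$ in an $n$-vertex graph can be found deterministically in $2^{O(\sqrt{k})}n$ time. The graph may be directed, and if its edges are weighted then the cycle found has minimum weight. The best previous linear time algorithms have dependence $2^{O(k)}$ on $k$. Previous subexponential algorithms take $2^{\sqrt{k}\,{\rm polylog}\,k}n^{O(1)}$ time and, for general minor-closed families, are randomized. The proof does not use the graph minor structure theorem.
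\end{abstract}

\section{Introduction}

Our graphs are finite and have no loops or parallel edges, although a directed graph may contain two opposite arcs. Adjacency, connectivity and minors always refer to the underlying undirected graph. A family $\C$ of graphs is {\em proper minor-closed} if it is closed under taking minors and omits some graph. For every such family there is an $h$ for which all members of $\C$ are {\em $K_h$-minor-free}. Planar graphs are an example, with $h=5$.

The {\em $k$-cycle problem} asks for a simple cycle with exactly $k$ vertices in a given $n$-vertex graph. For graphs from a proper minor-closed family, Alon, Yuster and Zwick \cite{AYZ} gave a randomized $k^{O(k)}n$ algorithm. Yuster \cite{yuster} improved this to $2^{O(k)}n$ with randomization and to $2^{O(k)}n\log n$ without it. A separate line of research gives up linear time in exchange for a subexponential dependence on $k$. It recently reached all proper minor-closed families, through the randomized $2^{\tilde O(\sqrt k)}n^{O(1)}$ algorithm of Marx, Pilipczuk and Pilipczuk \cite{MPP}. Here $\tilde O$ hides factors polylogarithmic in $k$.

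We improve on both lines at once. Our algorithm is deterministic, it is linear in $n$, and its exponent has no logarithmic factors.

\begin{theorem}\label{t:main}
Let $\C$ be a proper minor-closed family. There is a deterministic algorithm that, given $k \ge 3$ and a directed or undirected $n$-vertex graph $G \in \C$ with edge weights, finds a simple cycle of size $k$ of minimum weight, or reports that there is no simple cycle of size $k$, in $2^{O(\sqrt k)}n$ time. More precisely, for $K_h$-minor-free graphs the running time is $2^{O(h^{3/2}\sqrt k)}n$, where the hidden constant is absolute.
\end{theorem}

We use the word RAM model. Edge weights may have any sign, and are only added and compared, at unit cost. The theorem also gives a minimum weight simple directed path with $k$ vertices in the same time. For this, add one vertex, join it in both directions to all the others by arcs of sufficiently negative weight, and look for a cycle of size $k+1$. The new graph is $K_{h+1}$-minor-free.

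To our knowledge, neither a $2^{O(\sqrt k)}n^{O(1)}$ algorithm nor a $2^{o(k)}n$ algorithm for $k$-cycle was known even for unweighted undirected planar graphs. For $k=n$ the theorem matches, up to the constant in the exponent, the best known bound for planar Hamiltonicity. We make no attempt to optimize that constant.

Section 2 describes the algorithm informally. Section 3 contains the decomposition lemmas, and Section 4 uses them to build the two main procedures. Section 5 combines the procedures and proves Theorem \ref{t:main}. Section 6 discusses whether the exponent $\sqrt k$ can be lowered.

\subsection{Related work}

In planar graphs, any pattern with $k$ vertices can be found in linear time, with dependence $k^{O(k)}$ by Eppstein \cite{eppstein} and $2^{O(k)}$ by Dorn \cite{dorn}. Bidimensionality \cite{DFHT} leads to a $2^{O(\sqrt k)}n^{O(1)}$ algorithm for {\em undirected unweighted $k$-path} in proper minor-closed families \cite{DFT}. That method needs a large grid minor to certify a solution, which fails for directed graphs, for weights, and for cycles of a prescribed size.

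Fomin, Lokshtanov, Marx, Pilipczuk, Pilipczuk and Saurabh \cite{FLMPPS} overcame this for apex-minor-free graphs. Their pattern covering technique gives a randomized $2^{O(\sqrt k\log^2 k)}n^{O(1)}$ algorithm. For planar graphs, Nederlof \cite{nederlof} obtained a deterministic $2^{\tilde O(\sqrt k)}n^{O(1)}$ algorithm. Bentert, Fomin and Golovach \cite{BFG} developed it into a deterministic framework for weighted problems in planar graphs, with typical running time $2^{\tilde O(\sqrt k)}n^{2.49}$. The algorithm of \cite{MPP} also builds on \cite{nederlof}, and reaches all excluded minors by way of the structure theorem. These works treat many patterns besides paths and cycles, and \cite{nederlof} also counts them. We do not consider those extensions. For general directed graphs, a deterministic algorithm for $k$-path with (effectively) subexponential dependence on $k$ would imply ${\rm FPT}={\rm W}[1]$ \cite{ELSX}.

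Several of our ingredients come from earlier work. Separators that are large but meet the solution sparsely, and rebalancing of the accumulated boundary, are central to \cite{nederlof,MPP,BFG}. Lemma \ref{l:sep} is the argument of Alon, Seymour and Thomas \cite{AST} carried out with vertex costs; see \cite{djidjev} for the planar case and \cite{BLR} for related $\ell_2$ bounds. Lemma \ref{l:forest} is a form of Dvo\v{r}\'ak's passage from separators to fractional fragility \cite{dvorak}. Lemma \ref{l:prune} is the rank-based method of Bodlaender, Cygan, Kratsch and Nederlof \cite{BCKN}. Lemma \ref{l:division} produces a division in the spirit of \cite{frederickson}, using the contraction scheme of \cite{CHW,LR} and a neighborhood count as in \cite{GHO}. Shrinking pieces with small boundary is modeled on protrusion replacement \cite{meta}. We prove all these lemmas in the form we need. The new ingredients are the weighting scheme of Lemmas \ref{l:list} and \ref{l:cells}, and the mutual recursion between halving and compression.

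\section{Algorithm outline}

In this section $h$ is constant, and $Z$ is the unknown vertex set of the cycle, or of the part of it that we are currently looking for.

\subsection{The losses in earlier algorithms}

The algorithm of \cite{yuster} colors the vertices at random and hopes that the colors repeat periodically along the cycle. Each vertex of $Z$ has to receive the right color, so the success probability is exponentially small in $k$.

The subexponential algorithms make guesses only about the vertices of $Z$ that lie on a separator. They find a separator in which $k^{O(1)}$ vertices are relevant and about $\sqrt k$ of these belong to $Z$. Enumerating the possible intersections already costs $2^{\Theta(\sqrt k\log k)}$. Moreover, a suitable separator has to be chosen from several candidates, and such choices are made along a recursion whose depth grows with $n$. This contributes further logarithmic factors in the exponent, as well as a polynomial factor in $n$.

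\subsection{Outline of the new algorithm}

We first remove the loss in the enumeration. We compute a short list of balanced separators, and a weight $q(v)$ for the vertices on them, such that some separator $S$ on the list satisfies
\begin{equation}\label{e:outline}
\sum_{v \in S} q(v)=O(\sqrt k) \qquad\mbox{and}\qquad \sum_{v \in S \cap Z}\frac{1}{q(v)}=O(\sqrt k).
\end{equation}
(Vertices that lie on very few of the separators are discarded.) However large $S$ is, only $2^{O(\sqrt k)}$ of its subsets are candidates for $S \cap Z$ under (\ref{e:outline}), and each has size $O(\sqrt k)$.

When we separate repeatedly, the boundary of a part collects vertices from many separators. To control it, we choose each separator to be balanced with respect to the old weights, and then multiply the old weights by $5/4$. On each side, the old contribution to the first sum in (\ref{e:outline}) is multiplied by at most $\frac23\cdot\frac54$, and the old contribution to the second by at most $\frac45$. Both sums thus stay $O(\sqrt k)$, although we know nothing about $Z$. The same process exposes any prescribed set $W$. If we give its vertices a small initial weight, then after $O(\log (k|W|))$ rounds they would be too heavy to remain inside any part, so they have all reached the boundary or been discarded. Since there are so few rounds, we can try all the separators on every list.

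We use this in two procedures, each dealing with partial solutions that have at most $t$ vertices. In {\em halving}, $W$ is a set that splits $Z$ evenly. This reduces a problem with budget $t$ on $N$ vertices to $2^{O(\sqrt t)}N^{O(1)}$ problems with budget $t/2$. In {\em compression}, $W$ is a portion of the boundary of a piece of the graph. This shows that, essentially, only $2^{O(\sqrt t)}$ vertices of the piece are needed for each boundary vertex.

Halving alone would pay $N^{O(1)}$ at each of its $\log k$ levels. We therefore shrink the graph before each halving step. We divide it into pieces of size $2^{O(\sqrt t)}$ with few boundary vertices, compress each piece, and repeat until about $2^{O(\sqrt t)}$ vertices remain. Compression itself calls halving, but only on small pieces. As a result the time $f(t)$ spent per vertex roughly satisfies $f(t) \le 2^{O(\sqrt t)}f(t/2)$, and so $f(k)=2^{O(\sqrt k)}$.

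\section{Separators and cells}

From now on fix $h \ge 3$ and put
\[
\gamma=\lceil h^{3/2}\rceil, \qquad \sigma(t)=\lceil \gamma\sqrt t\,\rceil .
\]
All constants hidden by $O(\cdot)$ are absolute, and $\log$ is to base $2$. For a function $f$ on vertices, $f(U)=\sum_{v\in U}f(v)$, and $\|f\|$ is the Euclidean norm. The set of vertices outside $U$ with a neighbor in $U$ is $N(U)$. Two vertex sets are {\em separated} if they are disjoint and no edge joins them.

In this section $H$ is a $K_h$-minor-free graph with vertex set $V$, where $|V| \le n$, and $t \ge 1$ is an integer. We write $\sigma=\sigma(t)$, $L=\lfloor \log n\rfloor+1$ and $w=16\gamma^2t^2L^3$. Polynomial time means polynomial in $n$, $t$, $\gamma$ and the bit length of the numerical input.

\begin{lemma}\label{l:sep}
Given $\mu,c:V \to \Q$, we can find in polynomial time a set $S$ with $c(S) \le \gamma\|c\|$ such that every component of $H-S$ has $\mu$-value at most $\mu(V)/2$.
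\end{lemma}
\begin{proof}
Assume $c \neq 0$, as otherwise $S=V$ will do. Put $R=\sqrt h\,\|c\|$, and call a set $U$ {\em big} if $\mu(U)>\mu(V)/2$. If $H$ has no big component, take $S=\emptyset$. Otherwise we maintain disjoint, connected, pairwise adjacent sets $B,M_1,\ldots,M_p$ such that
\[
B \mbox{ is big}, \qquad N(B) \subseteq M_1\cup\cdots\cup M_p, \qquad c(N(B)\cap M_i) \le R \ \mbox{ for all } i.
\]
These sets form a $K_{p+1}$ minor, so $p \le h-2$. Initially $B$ is the big component and $p=0$.

Let $A_i=N(M_i)\cap B$. We claim that we can find $Y \subseteq B$ with $c(Y) \le R$ such that either
\begin{enumerate}
\item[(1)] $Y$ is nonempty, connected and meets every $A_i$, or
\item[(2)] no component of $H[B \setminus Y]$ meets every $A_i$.
\end{enumerate}
If $p=0$, any single vertex satisfies (1). Otherwise take $p$ copies of $H[B]$, keeping the costs $c$. For $2 \le i \le p$ and $v \in A_i$, join the $(i-1)$st and the $i$th copy of $v$. The {\em sources} are the vertices of $A_1$ in the first copy, and the {\em targets} are all vertices of the last copy. Let $\delta(x)$ be the least total vertex cost of a path from a source to $x$. If some target has $\delta(x) \le R$, the projection of such a path to $B$ satisfies (1).

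Otherwise, for $0<\theta \le R$ let $Y_\theta=\{x: \delta(x)-c(x)<\theta \le \delta(x)\}$. Every path from a source to a target meets $Y_\theta$, namely at its first vertex with $\delta(x) \ge \theta$. Hence the projection of $Y_\theta$ satisfies (2). For uniformly random $\theta$ the expected cost of $Y_\theta$ is at most $p\|c\|^2/R \le R$. There are only polynomially many distinct sets $Y_\theta$, and we take the cheapest. This proves the claim.

If $H[B\setminus Y]$ has no big component, return $S=N(B)\cup Y$, whose cost is at most $(h-1)R \le \gamma\|c\|$. Otherwise let $B'$ be the big component. In case (1), add $Y$ as a new set $M_{p+1}$ and replace $B$ by $B'$.

In case (2), choose $i$ with $A_i \cap B'=\emptyset$. Let $M_i'$ be the component of $H[M_i \cup (B\setminus B')]$ containing $M_i$, and let $B''$ be the component of $H[B \setminus M_i']$ containing $B'$. Suppose $u \in M_i'$ has a neighbor $v \in B''$. Then $v \in B'$ by the maximality of $M_i'$. Since $M_i$ has no neighbor in $B'$, we get $u \in B \cap N(B') \subseteq Y$. Thus $c(N(B'')\cap M_i') \le R$, and we replace $M_i$ by $M_i'$ and $B$ by $B''$. Note that $B'' \ne B$, because $\emptyset \neq A_i \subseteq M_i'$.

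In both cases, drop the sets $M_j$ that are not adjacent to the new $B$. The invariants hold again and $B$ has become smaller, so there are at most $n$ iterations.
\end{proof}

An {\em elimination forest} of a graph is a rooted forest on its vertex set in which the two ends of every edge of the graph are an ancestor and a descendant. A {\em root path} is either the empty set or a vertex together with all its ancestors. The {\em height} is the largest size of a root path.

\begin{lemma}\label{l:forest}
We can compute in polynomial time $4tL$ pairs $(X,F)$, where $X \subseteq V$ and $F$ is an elimination forest of $H-X$ of height at most $w$, such that every set of at most $t$ vertices is disjoint from one of the sets $X$.
\end{lemma}
\begin{proof}
Given a positive function $a$ on $V$, we first construct one pair with $a(X) \le a(V)/(4t)$. Let $\epsilon=1/(4tL)$, and process a nonempty set $U$, initially $V$, as follows. Let $U^+$ consist of the vertices $v\in U$ with $a(v)>\epsilon^2a(U)/\gamma^2$, so $|U^+| \le \gamma^2/\epsilon^2$. Let $c$ be $0$ on $U^+$ and equal to $a$ on $U \setminus U^+$. Then $\|c\| \le \epsilon a(U)/\gamma$. Lemma \ref{l:sep}, applied to $H[U]$ with $\mu\equiv 1$, gives a set $S$ with $a(S\setminus U^+) \le \epsilon a(U)$. Put $S \setminus U^+$ into $X$, arrange $S \cap U^+$ as a path, and hang below it the forests obtained recursively for the components of $H[U\setminus S]$. The recursion has at most $L$ levels, and the sets on one level are disjoint. So the height is at most $L\gamma^2/\epsilon^2=w$, and $a(X) \le L\epsilon a(V)=a(V)/(4t)$.

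Now start with $a \equiv 1$ and repeat the construction $4tL$ times, each time doubling $a$ on the set $X$ obtained. At the end $a(V) \le n(1+\frac{1}{4t})^{4tL}<2^{3L}$, so each vertex lies in fewer than $3L$ of the sets. Any $t$ vertices therefore meet fewer than $3tL$ of them.
\end{proof}

The next lemma is the precise form of (\ref{e:outline}). The three sets of a triple need not cover $V$.

\begin{lemma}\label{l:list}
Given $\mu:V\to\Q$, we can compute in polynomial time a function $\rho:V \to \Q$ and a list of at most $8tL$ triples $(U_1,U_2,S)$ of disjoint vertex sets with the following properties.
\begin{enumerate}
\item[(i)] In every triple, $U_1$ and $U_2$ are separated, $\mu(U_1),\mu(U_2) \le \frac23\mu(V)$, the function $\rho$ is positive on $S$, and $\rho(S) \le 16\sigma$.
\item[(ii)] For every $Z\subseteq V$ with $|Z| \le t$, some triple satisfies $Z \subseteq U_1\cup U_2\cup S$ and $\sum_{v \in Z\cap S}1/\rho(v) \le 16\sigma$.
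\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=8tL$ and start with $c \equiv 2^{-L}$, so that $\|c\| \le 1$. For $j=1,\ldots,m$, let $S_j$ be given by Lemma \ref{l:sep} for $\mu$ and the current $c$, and then increase $c(v)$ by $\min\{c(v),1\}$ for each $v \in S_j$. Such an update increases $\|c\|^2$ by at most $3c(S_j) \le 3\gamma\|c\|$, and hence increases $\|c\|$ by at most $3\gamma/2$. So at the end $\|c\| \le 1+3\gamma m/2 \le 2\gamma m$.

Let $x_v$ be the number of indices $j$ with $v \in S_j$, and let $p_v=x_v/m$. Call $v$ {\em frequent} if $x_v>2L$. The cost of a frequent vertex was doubled $L$ times and afterwards increased by $1$ each time, so its final cost is $1+x_v-L>x_v/2$. Therefore
\[
\sum_{v\ {\rm frequent}}p_v^2 \le \frac{4\|c\|^2}{m^2} \le 16\gamma^2 .
\]
Put $\rho(v)=tp_v/(4\sigma)$, and let $S_j^+$ be the set of frequent vertices of $S_j$. Each component of $H-S_j$ has $\mu$-value at most $\mu(V)/2$, so the components can be grouped greedily into two sets $U_1,U_2$ of $\mu$-value at most $\frac23\mu(V)$ each. We put $(U_1,U_2,S_j^+)$ on the list if $\rho(S_j^+) \le 16\sigma$. This gives (i).

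For (ii), choose $j$ uniformly at random. A vertex that is not frequent lies in $S_j$ with probability at most $2L/m=1/(4t)$. So $Z$ meets $S_j \setminus S_j^+$ with probability at most $1/4$. Also,
\[
\mathbb{E}\,\rho(S_j^+)=\frac{t}{4\sigma}\sum_{v\ {\rm frequent}}p_v^2 \le 4\sigma,
\qquad
\mathbb{E}\sum_{v \in Z\cap S_j^+}\frac{1}{\rho(v)} \le |Z|\cdot\frac{4\sigma}{t} \le 4\sigma .
\]
By Markov's inequality, each of these two random variables exceeds $16\sigma$ with probability at most $1/4$. Some $j$ avoids all three bad events.
\end{proof}

The subproblems of our dynamic program are the following objects.

\begin{definition}[cell, split]\label{d:cell}
A {\em cell} is a pair $(A,T)$ of disjoint vertex sets. We call $A$ its {\em interior}, the members of $T$ its {\em terminals}, and $|A|+|T|$ its {\em size}. A {\em split} of $(A,T)$ is a pair of cells $(A_1,T_1),(A_2,T_2)$ such that $A_1$, $A_2$ and the {\em seam} $(T_1\cup T_2)\setminus T$ are pairwise disjoint subsets of $A$, and $A_1,A_2$ are separated.
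\end{definition}

\begin{definition}[$Z$-tree]\label{d:tree}
Let $Z \subseteq V$. A {\em $Z$-tree} in $H$ is a complete binary tree whose nodes are cells, with root $(V,\emptyset)$, such that:
\begin{enumerate}
\item[(a)] Every node $(A,T)$ satisfies $N(A)\cap Z \subseteq T$.
\item[(b)] The two children of a non-leaf node $(A,T)$ form a split of it, and every vertex of $Z \cap A$ lies in the interior of a child or in the seam.
\end{enumerate}
\end{definition}

By (b), the interiors of the leaves are pairwise separated, and every vertex of $Z$ is in the interior of a leaf or is a terminal of some node.

\begin{lemma}\label{l:cells}
Given $W \subseteq V$ with $|W| \le w$, we can compute in $2^{O(\sigma)}n^{O(1)}$ time families of cells $\F_0,\ldots,\F_\ell$ with the following properties.
\begin{enumerate}
\item[(i)] $\sum_i|\F_i| \le 2^{O(\sigma+\log^2L)}$, and every cell has at most $88\sigma$ terminals.
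\item[(ii)] The interior of every cell in $\F_\ell$ is disjoint from $W$.
\item[(iii)] For every $Z \subseteq V$ with $|Z| \le t$ there is a $Z$-tree of depth $\ell$ whose nodes at depth $i$ belong to $\F_i$, for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell$ be the least integer with $(5/4)^\ell>96\sigma w$. Since $\gamma \le \sigma$ and $t \le \sigma^2$, we have $\ell=O(\log(\sigma L))$.

{\bf States}. A {\em state} is a triple $(U,B,q)$, where $B \subseteq U \subseteq V$ and $q:U \to \Q$ is positive on $B$. The only state of level $0$ is $(V,\emptyset,q)$, where $q$ is $1/w$ on $W$ and $0$ elsewhere. For each state $(U,B,q)$ of level less than $\ell$, apply Lemma \ref{l:list} to $H[U]$ with $\mu=q$. Each triple $(U_1,U_2,S)$ on the list yields two states of the next level. For $j=1,2$ they are
\[
\big(U_j\cup S,\ (B\cap U_j)\cup S,\ q_j\big), \qquad
q_j(v)=\begin{cases} \frac54 q(v) & \mbox{if } v \in U_j,\\ \rho(v) & \mbox{if } v \in S.\end{cases}
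\]
Level $i$ has at most $(16tL)^i$ states, so the total number of states is $2^{O(\log^2(\sigma L))}=2^{O(\sigma+\log^2L)}$. Since $q_j(U_j\cup S) \le \frac56q(U)+16\sigma$, induction shows that every state satisfies
\begin{equation}\label{e:mass}
q(U) \le 96\sigma .
\end{equation}

{\bf Cells}. For a state $(U,B,q)$, call $T \subseteq B$ {\em cheap} if $\sum_{v\in T}1/q(v) \le 80\sigma$. Let $\F_i$ consist of the cells $(U\setminus B,T)$, over all states of level $i$ and all their cheap sets. By (\ref{e:mass}), a cheap set satisfies
\[
|T| \le \frac12\sum_{v\in T}\Big(q(v)+\frac{1}{q(v)}\Big) \le 88\sigma .
\]
Using $e^{-1/x} \le x$ for $x>0$, the number of cheap sets of a state is at most
\[
e^{80\sigma}\sum_{T \subseteq B}\,\prod_{v\in T}e^{-1/q(v)}
\le e^{80\sigma}\prod_{v\in B}(1+q(v)) \le e^{176\sigma}.
\]
Subsets of cheap sets are cheap, so backtracking lists them in polynomial time per set. This proves (i), and also the time bound because $\log^2L=O(L)$.

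Once a vertex enters $B$, it stays in $B$ for as long as it stays in $U$. Hence a vertex of $W$ that lies in $U\setminus B$ at level $\ell$ has $q$-value $(5/4)^\ell/w>96\sigma$. By (\ref{e:mass}) there is no such vertex, which proves (ii).

{\bf The tree}. Fix $Z$. Starting from level $0$, choose at each state $(U,B,q)$ reached a triple that satisfies Lemma \ref{l:list}(ii) for $Z\cap U$, and continue with its two states. Label the state $(U,B,q)$ with the cell $(A,T)=(U\setminus B,Z\cap B)$. If $Z \cap B$ is cheap, then for $B_j=(B\cap U_j)\cup S$ we have
\[
\sum_{v \in Z\cap B_j}\frac{1}{q_j(v)} \le \frac45\cdot 80\sigma+16\sigma=80\sigma .
\]
So all labels belong to the appropriate families.

The children of $(A,T)$ have interiors $A_j=U_j\setminus B$ and seam $(Z\cap S)\setminus B$. As $Z\cap U \subseteq U_1\cup U_2\cup S$, condition (b) of Definition \ref{d:tree} holds. Condition (a) is trivial at the root. Assume it for $(A,T)$, and let $v \in N(A_j)\cap Z$. Then $v \in A\cup T \subseteq U$, so $v \in U_1\cup U_2\cup S$. Since $v$ has a neighbor in $U_j$, it is not in $U_{3-j}$. Since $v \notin A_j$, it follows that $v \in Z \cap B_j$, as required.
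\end{proof}

\section{The algorithm}

Let $G$ be the input graph. If it is undirected, replace each edge by two opposite arcs of the same weight. As $k \ge 3$, this does not change the problem. From now on a {\em $k$-cycle} is the arc set of a simple directed cycle of size $k$ in $G$.

For an arc set $P$, let $V(P)$ be the set of ends of its arcs, and let $P_A$ be the set of its arcs having at least one end in $A$. For a cell $(A,T)$, let $E(A,T)$ be the set of arcs of $G$ with one end in $A$ and the other in $A\cup T$.

\begin{definition}[rerouting]\label{d:reroute}
A $k$-cycle $C'$ is an {\em $A$-rerouting} of a $k$-cycle $C$ if $C'\setminus C'_A=C\setminus C_A$, $V(C')\setminus A=V(C)\setminus A$, and the weight of $C'$ is at most that of $C$.
\end{definition}

This relation is reflexive and transitive. An $A$-rerouting $C'$ of $C$ has the following immediate properties.
\begin{enumerate}
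\item[(R1)] If $A \subseteq A'$, then $C'$ is an $A'$-rerouting of $C$, and $|V(C')\cap A'|=|V(C)\cap A'|$.
\item[(R2)] If $A$ and $A'$ are separated, then $C'_{A'}=C_{A'}$.
\item[(R3)] If $A \subseteq A'$ and $C$ avoids $A'\setminus A$, then so does $C'$, and hence $C'_{A'}=C'_A$.
\end{enumerate}

\begin{definition}[table]\label{d:table}
A family $\R$ of arc sets {\em represents $P$ in $A$} if every $k$-cycle $C$ with $C_A=P$ has an $A$-rerouting $C'$ with $C'_A \in \R$. A {\em $t$-table} for a cell $(A,T)$ is a family of at most $(k+1)8^{|T|}$ subsets of $E(A,T)$, each with at most $k$ arcs, that represents in $A$ every $P \subseteq E(A,T)$ with $|V(P)\cap A| \le t$.
\end{definition}

A $k$-table for $(V(G),\emptyset)$ contains a $k$-cycle of minimum weight whenever a $k$-cycle exists, so our goal is to compute such a table. The first two lemmas provide the basic operations on families.

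\begin{lemma}[after \cite{BCKN}]\label{l:prune}
Given a vertex set $T$ and a family $\PP$ of sets of at most $2k$ arcs, we can compute, in time polynomial in $|\PP|$, $k$ and $2^{|T|}$, a subfamily $\prune_T(\PP)$ of at most $(k+1)8^{|T|}$ sets of at most $k$ arcs with the following property. Let $Q$ be an arc set that shares no arc, and no vertex outside $T$, with any member of $\PP$. If $P \in \PP$ and $P\cup Q$ is a $k$-cycle, then there is $P' \in \prune_T(\PP)$, no heavier than $P$, such that $P'\cup Q$ is a $k$-cycle and $V(P')\cap T=V(P)\cap T$.
\end{lemma}
\begin{proof}
We may discard a member of $\PP$ unless it is empty, or a $k$-cycle, or a union of vertex-disjoint directed paths with all ends in $T$ and at most $k$ arcs in total. Classify the remaining members by their number of arcs and by the in-degree and out-degree of each vertex of $T$. There are at most $(k+1)4^{|T|}$ classes. From a class consisting of the empty set or of $k$-cycles, keep one lightest member.

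In any other class, all members have the same nonempty set $T_1 \subseteq T$ of path ends. Fix $v_0 \in T_1$. For a system $P$ of disjoint paths with set of ends $T_1$, define a vector $\phi_P$ over $\mathbb{F}_2$, indexed by the sets $Y$ with $v_0 \in Y \subseteq T_1$. Its entry at $Y$ is $1$ exactly when every path of $P$ has both or neither of its ends in $Y$. Scan the class by nondecreasing weight, and keep a member if its vector is independent of those kept before. At most $2^{|T|}$ members are kept.

Suppose that $P$ is in this class and $P\cup Q$ is a $k$-cycle. Then $Q$ is also a system of disjoint paths with set of ends $T_1$. For any $P'$ in the class, $P'\cup Q$ has $k$ arcs and is a union of some number $\kappa$ of disjoint directed cycles, each meeting $T_1$. Exactly $2^{\kappa-1}$ sets $Y$ have $\phi_{P'}(Y)=\phi_Q(Y)=1$. So $\langle\phi_{P'},\phi_Q\rangle=1$ if and only if $P'\cup Q$ is a $k$-cycle. Now $\phi_P$ is a sum of vectors of kept members no heavier than $P$, and $\langle\phi_P,\phi_Q\rangle=1$. One of these members is the required $P'$.
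\end{proof}

In particular, if a family of subsets of $E(A,T)$ represents $P$ in $A$, then it still does after applying $\prune_T$. To see this, take $Q=C\setminus C_A$ in the lemma.

\begin{lemma}[gluing]\label{l:glue}
Let $(A,T)$ be a cell, and let $S,A_1,\ldots,A_p$ be pairwise disjoint subsets of $A$, with the $A_i$ pairwise separated. Let $\R_i$ be a family of subsets of $E(A_i,T\cup S)$, each with at most $k$ arcs. In time polynomial in $p$, $k$, $2^{|T\cup S|}$ and $\sum_i|\R_i|$, we can compute a family $\R$ of at most $(k+1)8^{|T|}$ subsets of $E(A,T)$, each with at most $k$ arcs, with the following property. If $P \subseteq E(A,T)$ satisfies $V(P)\cap A \subseteq S\cup A_1\cup\cdots\cup A_p$, and each $\R_i$ represents $P_{A_i}$ in $A_i$, then $\R$ represents $P$ in $A$.
\end{lemma}
\begin{proof}
Let $E_i=E(A_i,T\cup S)$ for $i \le p$. Let $E_{p+1},\ldots,E_m$ be the one-element subsets of $E(S,T)$, and put $\R_i=\{\emptyset,E_i\}$ for $i>p$. The sets $E_i$ are disjoint subsets of $E(A,T)$, and they cover any $P$ as in the statement. Compute
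\[
\PP_0=\{\emptyset\}, \qquad
\PP_i=\prune_{T\cup S}\big(\{P'\cup P'': P'\in\PP_{i-1},\ P''\in\R_i\}\big), \qquad
\R=\prune_T(\PP_m).
\]

Let $C$ be a $k$-cycle with $C_A=P$. We show by induction on $i$ that $C$ has an $A$-rerouting $C^i$ such that $C^i_A$ is the union of a member of $\PP_i$ and the sets $P\cap E_j$ with $j>i$. Take $C^0=C$. For $i \le p$ we have $C^{i-1}_{A_i}=P\cap E_i=P_{A_i}$, so an $A_i$-rerouting replaces this part by a member of $\R_i$ and changes no other arc. For $i>p$, the set $P \cap E_i$ is already in $\R_i$. The part of the resulting cycle in $E_1\cup\cdots\cup E_i$ belongs to the family that is pruned to obtain $\PP_i$. The rest $Q$ of the cycle consists of arcs from later sets $E_j$ and arcs with no end in $A$. So $Q$ shares no arc, and no vertex outside $T\cup S$, with $E_1\cup\cdots\cup E_i$. Lemma \ref{l:prune} now gives $C^i$. Thus $\PP_m$ represents $P$ in $A$, and so does $\R$.
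\end{proof}

We now give the two main procedures. In both, $t \ge 1$, $\sigma=\sigma(t)$, the given cell has size at most $n$, where $n \ge 2$, and $L=\lfloor\log n\rfloor+1$.

\begin{lemma}[procedure \textsc{Halve}]\label{l:halve}
A $t$-table for a cell $(A,T)$ can be computed in $2^{O(\sigma+|T|)}(kn)^{O(1)}$ time, in addition to $2^{O(\sigma)}n^{O(1)}$ requests for $\lfloor t/2\rfloor$-tables. Each request concerns a cell contained in $A \cup T$ with at most $|T|+88\sigma$ terminals.
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:forest} to $G[A]$. For each pair $(X,F)$ and each root path $W$ of $F$, apply Lemma \ref{l:cells} to $G[A\setminus X]$ and $W$. For $i=\ell,\ldots,0$ and each cell $(A',T')\in\F_i$, we compute a family $\R_i(A',T')$ of subsets of $E(A',T\cup T')$, as follows.

{\bf Leaf step}. If $i=\ell$, request a $\lfloor t/2\rfloor$-table for $(A_j,T\cup T')$ for each component $A_j$ of $G[A']$. Combine these tables by Lemma \ref{l:glue}, applied to the cell $(A',T\cup T')$ with $S=\emptyset$.

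{\bf Split step}. If $i<\ell$, go over all pairs of cells in $\F_{i+1}$ that form a split of $(A',T')$. For each pair, combine their two families by Lemma \ref{l:glue}, applied to $(A',T\cup T')$ with $S$ equal to the seam. Take the union of the results and apply $\prune_{T\cup T'}$.

Finally, take the union of the families $\R_0(A\setminus X,\emptyset)$ over all choices of $(X,F)$ and $W$, apply $\prune_T$, and return the result. The bounds on time and on requests follow from Lemma \ref{l:cells}(i), since every terminal set used has size $|T|+O(\sigma)$.

To prove correctness, let $P \subseteq E(A,T)$ be such that $Z=V(P)\cap A$ has at most $t$ vertices. Choose $(X,F)$ with $X\cap Z=\emptyset$. There is a root path $W$ such that every component of $G[A\setminus(X\cup W)]$ contains at most $t/2$ vertices of $Z$. Indeed, take the root path of a deepest vertex whose subtree contains more than $t/2$ vertices of $Z$, or $W=\emptyset$ if there is no such vertex. Each component then lies in a subtree with at most $t/2$ vertices of $Z$, or avoids a subtree with more than $t/2$ of them.

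Consider the $Z$-tree of Lemma \ref{l:cells}(iii) for these choices. By condition (a), each of its nodes $(A',T')$ satisfies $P_{A'} \subseteq E(A',T\cup T')$. We claim that the family of this node represents $P_{A'}$ in $A'$. At a leaf, $A'$ avoids $W$, so each component $A_j$ of $G[A']$ has at most $\lfloor t/2\rfloor$ vertices of $Z$. Its table therefore represents $P_{A_j}$, and Lemma \ref{l:glue} gives the claim. At any other node, the claim follows from the claim for its children, condition (b), and Lemma \ref{l:glue}. At the root we conclude that $\R_0(A\setminus X,\emptyset)$ represents $P$ in $A\setminus X$. A cycle $C$ with $C_A=P$ avoids $X$, so by (R1) and (R3) this family also represents $P$ in $A$.
\end{proof}

\begin{lemma}[procedure \textsc{Compress}]\label{l:compress}
Given a cell $(K,B)$, we can compute a set $K^* \subseteq K$ with
\[
|K^*| \le 2^{O(\sigma+\log^2L)}\,k^2\,(|B|+1)
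\]
such that every $k$-cycle $C$ with $C_K \subseteq E(K,B)$ and $|V(C)\cap K| \le t$ has a $K$-rerouting $C'$ with $C'_K \subseteq E(K^*,B)$. This takes $2^{O(\sigma)}(kn)^{O(1)}$ time, in addition to $2^{O(\sigma)}n^{O(1)}$ requests for $t$-tables. Each request concerns a cell contained in $K \cup B$ with at most $176\sigma$ terminals.
\end{lemma}
\begin{proof}
We use Lemmas \ref{l:forest} and \ref{l:cells} with $3t$ in place of $t$. Thus $w=16\gamma^2(3t)^2L^3$, and $\sigma(3t) \le 2\sigma$. Apply Lemma \ref{l:forest} to $H=G[K\cup B]$, and do the following for each pair $(X,F)$.

Let $Y$ be the union of the root paths of the vertices of $B\setminus X$, so $|Y| \le w|B|$. For $y \in Y$, let $W_y$ be the root path of $y$, and let $K_y$ be the union of the subtrees rooted at those children of $y$ that are not in $Y$. Use one additional index $y=0$, with $W_0=\emptyset$ and $K_0$ the union of the trees of $F$ that avoid $Y$. The sets $K_y$ are pairwise separated subsets of $K$, and they partition $V(H)\setminus(X\cup Y)$. All neighbors of $K_y$ in $H-X$ lie in $W_y$.

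For each $y$, apply Lemma \ref{l:cells} to $H[K_y\cup W_y]$ and $W_y$, and request a $t$-table for each cell of the last family $\F_\ell$. The interiors of these cells are subsets of $K_y$. Mark the vertices of $Y$, the terminals of all cells in all the families, and the ends of all arcs that appear in the tables.

Let $K^*$ be the set of vertices of $K$ that are marked for some $(X,F)$. There are $12tL$ pairs $(X,F)$, each with at most $w|B|+1$ indices $y$. Each index gives $2^{O(\sigma+\log^2L)}$ cells, and each cell marks $2^{O(\sigma)}k^2$ vertices. This gives the bound on $|K^*|$. The bounds on time and on requests follow in the same way.

Let $C$ be as in the statement, and put $Z=V(C_K)$. Then $Z \subseteq K\cup B$ and $|Z| \le 3t$. Choose $(X,F)$ with $X\cap Z=\emptyset$. For each $y$ take the tree given by Lemma \ref{l:cells}(iii) for $Z\cap(K_y\cup W_y)$. The leaves of all these trees have pairwise separated interiors, and every vertex of $Z$ outside these interiors is marked.

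Let $(A,T)$ be one of the leaves, with $A \subseteq K_y$. An arc of $C_A$ has both ends in $Z$, hence in $K_y\cup W_y$, and hence in $A\cup T$ by condition (a). So $C_A \subseteq E(A,T)$, and the table of $(A,T)$ represents $C_A$ in $A$. By (R2), we can reroute in the leaves one after another, replacing each $C_A$ by a member of the corresponding table. The result is a $K$-rerouting $C'$ with $C'_K \subseteq E(K,B)$, all of whose vertices in $K$ are marked.
\end{proof}

\section{Linear time}

It remains to divide a large graph, in linear time, into pieces that can be compressed. A graph is {\em $d$-degenerate} if its vertices can be ordered so that each has at most $d$ later neighbors. By the theorem of Kostochka \cite{kostochka} and Thomason \cite{thomason}, all $K_h$-minor-free graphs are $d$-degenerate for some $d=O(h\sqrt{\log h})=O(\gamma)$. Such an ordering can be found in linear time. It also lets us extract any induced subgraph with $u$ vertices in $O(du)$ time.

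\begin{lemma}\label{l:division}
Let $H$ be a $K_h$-minor-free graph with $n$ vertices, let $T \subseteq V(H)$, and let $\Delta \ge 2$ be an integer. In $(\gamma\Delta)^{O(1)}n$ time we can find a set $X \supseteq T$ and a partition of $V(H)\setminus X$ into pairwise separated nonempty sets $K_1,\ldots,K_p$ such that $|K_i|+|N(K_i)| \le 2\Delta^5$ for all $i$, and
\[
|X|+\sum_{i=1}^p\big(|N(K_i)|+1\big) \le 2^{O(\gamma)}\Big(\frac n\Delta+|T|+1\Big).
\]
\end{lemma}
\begin{proof}
Let $X_0$ be the set of vertices of degree more than $\Delta$, so $|X_0| \le 2dn/\Delta$. Put $r=\Delta^4$. We maintain a partition of $H-X_0$ into connected {\em clusters} of size at most $r$, starting with singletons. Let $e$ be the number of edges between different clusters. Initially $e \le dn$. One round consists of the following two steps.

{\bf Merging step}. Contract the clusters, and give each edge of the resulting minor a value equal to the number of edges of $H$ that it stands for. In a $d$-degenerate ordering of this minor, let each cluster that has later neighbors choose as its parent one joined to it by an edge of largest value. This gives a rooted forest of total value at least $e/d$. Splitting its edges by the parity of their depth gives two forests of vertex-disjoint stars, one of which has value at least $e/(2d)$. Merge each of its stars into one cluster. A cluster has at most $\Delta r$ neighboring clusters, so the merged clusters have size at most $r+\Delta r^2$.

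{\bf Cutting step}. While there is a cluster of size $u>r$, apply Lemma \ref{l:sep} to it with $\mu\equiv c\equiv 1$. The at most $\gamma\sqrt u$ vertices of the separator become singleton clusters, and the remaining components become clusters. Charge $\gamma/\sqrt u$ to each of the $u$ vertices. The sizes at which a given vertex is charged exceed $r$ and at least halve each time, so its total charge is at most $4\gamma/\sqrt r$. Thus the separators have at most $4\gamma n/\Delta^2$ vertices in total, and $e$ grows by at most $4\gamma n/\Delta$.

A round takes $(\gamma\Delta)^{O(1)}n$ time, using bucket sorting for the contraction, and replaces $e$ by at most $(1-\frac1{2d})e+4\gamma n/\Delta$. After $\lceil 2d\ln(d\Delta)\rceil$ rounds we have $e \le (1+8d\gamma)n/\Delta$. Let $X$ consist of $X_0$, $T$, and the ends of the edges between clusters. Then $|X| \le |T|+O(d\gamma n/\Delta)$, and each component of $H-X$ has at most $r$ vertices and at most $\Delta r$ neighbors.

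{\bf Grouping step}. We first bound the number of neighborhoods of these components. For the analysis only, build a graph $J$ on $X$, initially without edges. Go over the components $K$, and whenever $N(K)$ contains two vertices not yet adjacent in $J$, add one edge between two such vertices. The graph $J$ is a minor of $H$, so at most $d|X|$ components add an edge. The neighborhood of any other component is a clique of $J$. As $J$ is $d$-degenerate, it has at most $2^d|X|+1$ cliques, including the empty one, and each has size at most $d+1$. So there are at most $(d+2^d)|X|+1$ distinct neighborhoods, and at most $d|X|$ components have more than $d+1$ neighbors.

Each component with more than $d+1$ neighbors becomes a set $K_i$ by itself. Contracting these components gives a minor of $H$ in which they and $X$ span at most $(d+1)|X|$ vertices, so their neighborhoods have total size at most $d(d+1)|X|$. Sort the other components by neighborhood, using radix sort. Pack those with the same neighborhood into sets $K_i$ of size at most $2r$, all but one of which have size at least $r$. This creates at most $n/r+(d+2^d)|X|+1$ sets, each with at most $d+1$ neighbors. Summing gives the stated inequality. Finally, $|K_i|+|N(K_i)| \le 2r+\Delta r \le 2\Delta^5$.
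\end{proof}

Let
\[
s(t)=\sigma(t)+\lceil\log(\gamma k)\rceil ,
\]
and let $\alpha \ge 2$ be an absolute integer constant, to be fixed below. The complete procedure is given in Algorithm \ref{a:table}. The requests made by \textsc{Compress} are answered by \textsc{Halve}, with the same $t$. The requests made by \textsc{Halve} are answered by \textsc{Table}, with $\lfloor t/2\rfloor$. Each call works on its own renumbered copy of the subgraph induced by its cell.

\begin{algorithm}[ht]
\caption{Computing a $t$-table for a cell}\label{a:table}
\begin{algorithmic}[1]
\Procedure{Table}{$A,T,t$}
\If{$t=0$} \Return $\{\emptyset\}$
\EndIf
\State $\Delta \gets 2^{\alpha s(t)}$
\While{$|A|>\Delta(|T|+1)$}
\State Apply Lemma \ref{l:division} to $H=G[A\cup T]$, $T$ and $\Delta$, obtaining $X,K_1,\ldots,K_p$
\For{$i=1,\ldots,p$}
\State $K_i^* \gets \textsc{Compress}(K_i,N_H(K_i),t)$
\EndFor
\State $A \gets (X\setminus T)\cup K_1^*\cup\cdots\cup K_p^*$
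\EndWhile
\State \Return $\textsc{Halve}(A,T,t)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{l:round}
The constant $\alpha$ can be chosen so that the following holds. Suppose that an iteration of the while loop replaces $A$ by $A'$, and that all requests in it are answered correctly. Then $|A'| \le |A|/2$, and every $t$-table for $(A',T)$ is a $t$-table for $(A,T)$.
\end{lemma}
\begin{proof}
Write $s=s(t)$. The cells passed to \textsc{Compress} have size at most $2\Delta^5$, so Lemma \ref{l:compress} applies with $L=5\alpha s+2$. Since $|A|>\Delta(|T|+1)$, we have $(|A|+|T|)/\Delta+|T|+1 \le 3|A|/\Delta$. Lemmas \ref{l:compress} and \ref{l:division} therefore give
\[
|A'| \le 2^{\beta(s+\log^2(\alpha s))}\cdot\frac{3|A|}{2^{\alpha s}}
\]
for an absolute constant $\beta$ that does not depend on $\alpha$. As $\log^2(\alpha s) \le 2\log^2\alpha+O(s)$, a sufficiently large $\alpha$ makes this at most $|A|/2$ for all $s \ge 1$.

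Let $C$ be a $k$-cycle with $C_A \subseteq E(A,T)$ and at most $t$ vertices in $A$. Each $K_i$ is a subset of $A$, and $C_{K_i} \subseteq E(K_i,N_H(K_i))$. By (R2), we can apply the reroutings of Lemma \ref{l:compress} in $K_1,\ldots,K_p$ in turn. This gives an $A$-rerouting $C'$ of $C$ that avoids $A\setminus A'$ and satisfies $C'_{A'} \subseteq E(A',T)$. By (R1) it has at most $t$ vertices in $A'$. Given a $t$-table $\R$ for $(A',T)$, there is thus an $A'$-rerouting $C''$ of $C'$ with $C''_{A'}\in\R$. By (R1) and (R3), $C''$ is an $A$-rerouting of $C$ and $C''_A\in\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The family $\{\emptyset\}$ is a $0$-table for every cell. If \textsc{Table} is correct for budget $\lfloor t/2\rfloor$, then \textsc{Halve} is correct for budget $t$ by Lemma \ref{l:halve}. Then so is \textsc{Compress}, by Lemma \ref{l:compress}, and so is \textsc{Table}, by Lemma \ref{l:round}. By induction, $\textsc{Table}(V(G),\emptyset,k)$ returns a $k$-table. We output a lightest member that is a $k$-cycle, or report that there is none.

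We now bound the running time. The positive budgets that occur are $t_i=\lfloor k/2^i\rfloor$ for $0 \le i \le \log k$, and
\begin{equation}\label{e:sum}
\sum_i s(t_i)=O\big(\gamma\sqrt k+\log k\cdot\log(\gamma k)\big)=O(\gamma\sqrt k).
\end{equation}
A call to \textsc{Halve} with budget $t$ either inherits its terminals from \textsc{Table}, or comes from \textsc{Compress} and has at most $176\sigma(t)$ terminals. Its own requests have at most $88\sigma(t)$ additional terminals. Hence every call to \textsc{Table} or \textsc{Halve} has at most $\tau=264\sum_i\sigma(t_i)=O(\gamma\sqrt k)$ terminals.

Let $f(t)$ be the maximum, over all calls $\textsc{Table}(A,T,t)$ that occur, of the running time divided by $|A|+|T|+1$. Then $f(0)=O(1)$. For $t \ge 1$, every call to \textsc{Halve} with budget $t$ concerns a cell of size at most
\[
\max\{2\Delta^5,\ (\Delta+1)(\tau+1)\}=2^{O(s(t))}.
\]
By Lemma \ref{l:halve}, such a call, including its requests, takes time at most
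\[
g(t)=2^{O(s(t))}\big(2^{O(\tau)}+f(\lfloor t/2\rfloor)\big).
\]
An iteration of the while loop works on at most $2|A|$ vertices and compresses at most $|A|$ pieces. Each compression takes $2^{O(s(t))}$ time and makes $2^{O(s(t))}$ calls to \textsc{Halve}. Together with Lemma \ref{l:division}, the iteration takes $2^{O(s(t))}g(t)|A|$ time. Since $|A|$ is at least halved in each iteration, the sum over the iterations is geometric, and
\[
f(t) \le 2^{O(s(t))}\big(2^{O(\tau)}+f(\lfloor t/2\rfloor)\big).
\]
Unrolling this recurrence and using (\ref{e:sum}) gives $f(k) \le 2^{O(\tau+\sum_i s(t_i))}=2^{O(\gamma\sqrt k)}$. The total running time is $2^{O(h^{3/2}\sqrt k)}n$.
\end{proof}

\section{The exponent}

The customary evidence that an exponent of $\sqrt k$ is optimal in planar graphs is the Exponential Time Hypothesis. Recent preprints \cite{openai,claude} report that this hypothesis is false, so we do not appeal to it. Instead we record a simple consequence of known reductions. It concerns Subset Sum with $N$ integers, for which all algorithms known to us need $2^{\Omega(N)}$ time in the worst case.

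\begin{proposition}\label{p:subset}
Suppose that $k$-cycle can be solved in $2^{o(\sqrt k)}n^{O(1)}$ time in unweighted planar graphs, both directed and undirected. Then Subset Sum with $N$ positive integers of $O(N)$ bits each can be solved in $2^{o(N)}$ time.
\end{proposition}
\begin{proof}
Let $a_1,\ldots,a_N$ be the integers, and let the Boolean variable $x_i$ indicate whether $a_i$ is selected. Lay out an $N\times O(N)$ array in which row $i$ is a ripple-carry adder that adds $x_ia_i$ to the sum in the previous row. Each position holds a copy of $x_i$, one bit of the partial sum, and a carry bit. A constant number of clauses of constant size relate it to the neighboring positions, and unit clauses force the last row to equal the target. The incidence graph of this formula can be drawn with $O(1)$ crossings per position. Lichtenstein's constant size crossover gadget \cite{lichtenstein} turns it into an equisatisfiable planar formula of size $O(N^2)$. Barbanchon and Grandjean \cite{BG} proved that planar satisfiability reduces to planar Hamiltonicity in linear time. We thus obtain an instance of $k$-cycle with $k=n=O(N^2)$.
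\end{proof}

We also observe that the hypothesis of Proposition \ref{p:subset} is used only for $k=n$. So lowering the exponent in Theorem \ref{t:main} to $o(\sqrt k)$ would require improving the $2^{O(\sqrt n)}$ bound for planar Hamiltonicity, and would give a subexponential algorithm for Subset Sum.

\end{document}
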